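# A spectral gap for ergodic torus automorphisms, with applications to equilibrium states and empirical processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the spectral gap technique applies to every ergodic automorphism of the torus, hyperbolic or not. For each real-analytic or Gevrey weight $g$, we construct a Banach space on which Gevrey functions act by multiplication and on which the weighted transfer operator has essential spectral radius at most $\theta\|g\|_\infty$, with $\theta<1$ independent of $g$. In particular, the Perron–Frobenius operator has a spectral gap. For potentials of small oscillation, we deduce that the pressure is real analytic, that the equilibrium state is exponentially mixing of all orders, and that it satisfies the empirical process central limit theorem. The proof combines Baker's theorem on linear forms in logarithms with Bessel's inequality.

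## 1. Introduction

Let $T$ be an ergodic automorphism of the torus $\mathbb T^d$, and write $S_nf=\sum_{i=0}^{n-1}f\circ T^i$. When $T$ is hyperbolic, the statistical properties of these sums all come from one fact. The transfer operator has a spectral gap on a Banach space on which regular functions act by multiplication. Perturbation theory then gives limit theorems, sharp large deviation estimates, analyticity of the pressure and exponential mixing of equilibrium states; see Hennion and Hervé [15].

Such spaces were constructed for hyperbolic maps by Blank, Keller and Liverani [3], Baladi and Tsujii [2] and Gouëzel and Liverani [13]. Faure and Roy [12] and Jézéquel [16] treated the analytic and Gevrey categories.

An ergodic automorphism may also have eigenvalues of modulus one. It then has no Markov partition and no nontrivial homoclinic point; see Lind [20] and Lindenstrauss and Schmidt [21]. The known constructions gain no regularity in the neutral direction. For instance, the compact embedding of Butterley, Kiamari and Liverani [5, Section 5.1] is obtained for a trivial neutral space. For some other partially hyperbolic systems, such as the contact flows of Tsujii [24], the missing contraction comes from the joint non-integrability of the stable and unstable directions. For a linear map these directions are jointly integrable.

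Limit theorems for non-hyperbolic automorphisms have therefore been proved by other means, and for Lebesgue measure. The CLT goes back to Leonov [19]. Le Borgne [18] and Dolgopyat [11] used martingale arguments. Empirical processes were studied by Dehling and Durieu [9], by Dedecker, Merlevède and Pène [8], and by Dehling, Durieu and Tusche [10]. In [9] and [10], these automorphisms are the principal example of a multiple mixing system to which the spectral gap technique does not apply.

Much less is known about other invariant measures. The constructions of Climenhaga, Pesin and Zelerowicz [7] and of Carrasco and Rodriguez Hertz [6] need a Bowen property along the center-stable leaves, or a potential that is constant along the center leaves. The latter condition forces the potential to be constant when these leaves are dense. To our knowledge, analyticity of $t\mapsto P(t\varphi)$ near $0$ was unknown even for trigonometric polynomials $\varphi$.

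Our aim is to bring all ergodic torus automorphisms within the spectral theory. We prove that the transfer operator with an arbitrary complex Gevrey weight is quasi-compact, on a space that admits multiplication by Gevrey functions.

The contraction in the neutral direction has an arithmetic source. By Baker's theorem, a frequency with neutral component of size $R$ does not return to any of its earlier positions during $R^\alpha$ steps. By a lemma of Katznelson [17], its successive transitions, taken over about $\log R$ steps each, are governed by *different* Fourier coefficients of one bounded function. By Bessel's inequality, most of these coefficients are polynomially small in $R$. This is exponential decay per unit of time.

Katznelson's lemma is a standard tool in this subject, and Lind [20] used bounds for linear forms in logarithms to study periodic points. Our weight in the hyperbolic directions follows [12] and [16]. The treatment of the neutral direction appears to be new. We do not obtain a gap for Hölder weights; Remark 2.3 explains the obstacle.

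Section 2 introduces the function spaces and states the main theorem. Section 3 treats positive and unimodular weights. In Section 4 we extend the empirical process CLT of [10] from Lebesgue measure to equilibrium states. The main theorem is proved in Section 5, and one technical lemma in the Appendix.

## 2. Main result

Let $Tx=Ax \bmod 1$, where $A\in GL_d(\mathbb Z)$ has no root of unity among its eigenvalues. We denote Lebesgue measure by $\lambda$ and put $B=A^\top$ and $e_k(x)=e^{2\pi i k\cdot x}$. Thus $e_k\circ T=e_{Bk}$.

Let $\mathbb R^d=E^u\oplus E^s\oplus E^c$ be the splitting into the unstable, stable and neutral spaces of $B$. Write $x=x^u+x^s+x^c$ and $x^h=x^u+x^s$. We fix $\gamma>1$ and a norm with $|x|=|x^u|+|x^s|+|x^c|$ such that $|k|\ge1$ on $\mathbb Z^d\setminus\{0\}$ and
$$
|Bx^u|\ge\gamma|x^u|,\qquad |Bx^s|\le\gamma^{-1}|x^s|,\qquad |B^nx^c|\le C(1+|n|)^d|x^c|\quad(n\in\mathbb Z).
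$$
Jordan blocks are allowed.

**Definition.** Fix $\sigma\in(0,1)$. For $a\ge0$, set
$$
\|f\|_{(a)}=\sum_{v\in\mathbb Z^d}|\hat f(v)|\,e^{a|v|^\sigma}.
$$
Let $\mathcal D$ be the space of functions for which all these norms are finite. Let $\mathcal D'$ be the space of linear functionals $u\mapsto\langle h,u\rangle$ on $\mathcal D$ that are bounded by one of them.

Each $\|\cdot\|_{(a)}$ is a Banach algebra norm, and $\mathcal D$ is invariant under composition with $T^{\pm1}$. The space $\mathcal D$ contains the real-analytic functions, and every Gevrey function belongs to it once $\sigma$ is small enough. Functions and measures are regarded as elements of $\mathcal D'$ by integration.

For $g\in\mathcal D$, we define
$$
Ku=g\cdot u\circ T,\qquad \langle L_gh,u\rangle=\langle h,Ku\rangle .
$$
On functions, $L_gh=(gh)\circ T^{-1}$. Thus $L=L_g$ is the transfer operator with weight $g$, and $L_1$ is the Perron–Frobenius operator.

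**Theorem 2.1.** *There are $\theta\in(0,1)$ and $\epsilon\in(0,\sigma)$, depending only on $T$ and $\sigma$, with the following property. For every nonzero $g\in\mathcal D$ there is a Banach space $\mathcal B\subset\mathcal D'$, containing $\mathcal D$ as a dense subspace, such that:*

(i) *For some $a>0$, $\ \|fh\|_{\mathcal B}\le\|f\|_{(a)}\|h\|_{\mathcal B}$ for all $f\in\mathcal D$ and $h\in\mathcal B$.*

(ii) *The operator $L$ is bounded on $\mathcal B$, and for some finite $F\subset\mathbb Z^d$ and some $C_0>0$,*
$$
\|Lh\|_{\mathcal B}\le\max\Big\{\theta\|g\|_\infty\|h\|_{\mathcal B},\ C_0\max_{k\in F}|\langle Lh,e_k\rangle|\Big\}.\tag{2.1}
$$
*The essential spectral radius of $L$ is at most $\theta\|g\|_\infty$.*

(iii) *$|\langle h,e_k\rangle|\le\omega(k)\|h\|_{\mathcal B}$, where $\omega(k)=\exp\big(|k^s|^\sigma-|k^u|^\sigma-|k^c|^\epsilon\big)$.*

*The same $\theta$ and $\epsilon$ serve for $T^{-1}$.*

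The proof is given in Section 5. By continuity, multiplication on $\mathcal B$ extends to all $f$ with $\|f\|_{(a)}<\infty$. The following statement is the case $\varphi=0$ of Theorem 3.1 below.

**Corollary 2.2.** *For $g=1$, there are $C>0$ and $\vartheta<1$ such that*
$$
\|L_1^nh-\langle h,1\rangle\|_{\mathcal B}\le C\vartheta^n\|h\|_{\mathcal B}\qquad(h\in\mathcal B,\ n\ge0).
$$

**Remark 2.3.** Property (i) is what makes the gap usable, and it has arithmetic content. Let $k_1,\dots,k_n$ be nonzero integer vectors, put $k_0=k_{n+1}=0$, and let $v_t=k_t-B^{-1}k_{t-1}$. Start from the function $1$, and alternately multiply by $e_{v_t}$ and apply $L_1$. This produces $e_{k_1},\dots,e_{k_n}$, which have mean zero, and then $1$ again. Hence Corollary 2.2 and (i) give
$$
n\le C\sum_t|v_t|^\sigma .
$$
In the same way, a gap on a space with Hölder multipliers would give $n\le C\sum_t\log(1+|v_t|)$. We cannot prove this stronger Diophantine inequality when $E^c\ne\{0\}$.

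## 3. Examples of weights

### 3.1. Example 1: Positive weights

Let $\varphi\in\mathcal D$ be real, and assume that
$$
\operatorname{osc}\varphi:=\max\varphi-\min\varphi<\log(1/\theta).\tag{3.1}
$$
No smallness of the derivatives of $\varphi$ is required. We take $g=e^\varphi$, and $\mathcal B$ and $a$ as in Theorem 2.1.

**Theorem 3.1.** *Under (3.1), there are $\Lambda\ge\min g$, $\vartheta<1$, a positive measure $h_\varphi\in\mathcal B$ and a continuous functional $\nu$ on $\mathcal B$ with $\nu(h_\varphi)=\nu(1)=1$, such that*
$$
\|\Lambda^{-n}L^nh-\nu(h)h_\varphi\|_{\mathcal B}\le C\vartheta^n\|h\|_{\mathcal B}\qquad(h\in\mathcal B,\ n\ge0).
$$

*Proof.* Put $m=\min g$, so that $m>\theta\|g\|_\infty$. Call $h\in\mathcal B$ positive if $\langle h,f\rangle\ge0$ whenever $0\le f\in\mathcal D$. Such an $h$ is a positive measure.

For positive $h\neq0$, we have $|\langle Lh,e_k\rangle|\le\langle Lh,1\rangle$ and $\langle Lh,1\rangle\ge m\langle h,1\rangle$. By (2.1), the ratio $q(h)=\|h\|_{\mathcal B}/\langle h,1\rangle$ satisfies
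$$
q(Lh)\le\max\{\theta\|g\|_\infty m^{-1}q(h),\,C_0\}.
$$
Thus, for all large $n$,
$$
\|L^nh\|_{\mathcal B}\le C_0\langle L^nh,1\rangle,\qquad|\langle L^nh,e_k\rangle|\le C_0\,\omega(k)\langle L^nh,1\rangle.\tag{3.2}
$$
The operator $K$ is the transfer operator of $T^{-1}$ with weight $g\circ T^{-1}$. After enlarging $C_0$, the same argument shows that, for $0\le f\in\mathcal D$ and all large $n'$,
$$
|\widehat{K^{n'}f}(k)|\le C_0\,\omega^*(k)\langle1,K^{n'}f\rangle,\qquad\omega^*(k)=\exp\big(|k^u|^\sigma-|k^s|^\sigma-|k^c|^\epsilon\big).\tag{3.3}
$$

Write $h'=L^nh$ and $f'=K^{n'}f$. Expanding $f'$ in its Fourier series gives
$$
\big|\langle h',f'\circ T^j\rangle-\langle h',1\rangle\langle1,f'\rangle\big|\le C_0^2\langle h',1\rangle\langle1,f'\rangle\sum_{k\ne0}\omega^*(k)\,\omega(B^jk).
$$
The general term of the sum is at most
$$
\exp\big(-(1-\gamma^{-j\sigma})|k^s|^\sigma-(\gamma^{j\sigma}-1)|k^u|^\sigma-|k^c|^\epsilon\big).
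$$
Since $k^u\ne0$ for $k\ne0$ (Lemma 5.1), the sum tends to $0$ as $j\to\infty$, by dominated convergence. Fix $j$ for which it is below $1/(2C_0^2)$. As $K^jf'$ lies between two constant multiples of $f'\circ T^j$, we get
$$
C_1^{-1}\langle L^nh,1\rangle\langle L^{n'}1,f\rangle\le\langle L^{n+j+n'}h,f\rangle\le C_1\langle L^nh,1\rangle\langle L^{n'}1,f\rangle\tag{3.4}
$$
for all large $n$ and $n'$. Here $C_1$ does not depend on $h$ or $f$.

Take $h=f=1$. The numbers $Z_n=\int e^{S_n\varphi}\,d\lambda$ then satisfy $Z_{n+n'}\asymp Z_nZ_{n'}$, so $Z_n\asymp\Lambda^n$ for some $\Lambda\ge m$. Put $\bar L=L/\Lambda$. Its essential spectral radius is less than $1$. By (3.2), its orbits are bounded on the dense subspace $\mathcal D$. Hence it has no eigenvalue of modulus greater than $1$, and no Jordan block on the unit circle.

Let $\Pi$ be the spectral projection onto the finite-dimensional space $\mathcal V$ that belongs to the unit circle. There is a sequence $n_i\to\infty$ with $\bar L^{n_i}\to\Pi$. So $\Pi$ preserves positivity, $h_\varphi:=\Pi1$ is nonzero, and $\mathcal V=\Pi\mathcal D$ is spanned by the cone $\mathcal V_+$ of its positive elements.

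Let $n=n'=n_i\to\infty$ in (3.4). We obtain $\bar L^jh\ge c\langle h,1\rangle h_\varphi$ for all $h\in\mathcal V_+$, with $c>0$. Moreover, $\bar L^j$ maps $\mathcal V_+$ onto itself, because its inverse on $\mathcal V$ is the limit of $\bar L^{n_i-j}$. Every nonzero $h\in\mathcal V_+$ therefore dominates a positive multiple of $h_\varphi$.

If $t$ is maximal with $h-th_\varphi\in\mathcal V_+$, this forces $h=th_\varphi$. Thus $\mathcal V=\mathbb Ch_\varphi$, and $\bar Lh_\varphi=h_\varphi$ by positivity. We define $\nu$ by $\Pi h=\nu(h)h_\varphi$. $\square$

Let $P$ denote the topological pressure.

**Theorem 3.2.** *Assume (3.1).*

(i) *For every real $f\in\mathcal D$, the function $t\mapsto P(\varphi+tf)$ is real analytic on the interval where $\varphi+tf$ satisfies (3.1). The equilibrium state $\mu=\mu_\varphi$ of $\varphi$ is unique, and $\mu(f)=\nu(fh_\varphi)$.*

(ii) *For all $p\ge q\ge1$ and all integers $i_0\le\dots\le i_p$,*
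$$
\Big|\operatorname{Cov}_\mu\Big(\prod_{j<q}f_j\circ T^{i_j},\ \prod_{j\ge q}f_j\circ T^{i_j}\Big)\Big|\le C^p\,\vartheta^{\,i_q-i_{q-1}}\prod_{j=0}^p\|f_j\|_{(a)}.\tag{3.5}
$$

(iii) *If $f$ is real and $\|f\|_{(a)}<\infty$, there are $\vartheta_1<1$ and functions $c,\Psi$, holomorphic near $0$ with $c(0)=1$ and $\Psi(0)=0$, such that uniformly near $0$,*
$$
\int e^{zS_nf}\,d\mu=c(z)\,e^{n\Psi(z)}\big(1+O(\vartheta_1^n)\big).
$$
*In particular, $f$ satisfies the CLT, and the $r$th cumulant of $S_nf$ is bounded by $nC^rr!$.*

*Proof.* By Theorem 2.1(i), the operators $L(z)h=L(e^{zf}h)$ depend holomorphically on $z$. By Theorem 3.1 and analytic perturbation theory, for small $z$ they have a simple leading eigenvalue $\Lambda(z)$ with a uniform gap, and $\Lambda'(0)=\Lambda\,\nu(fh_\varphi)$.

Bowen balls of length $n$ and small radius are translates of one another, of measure $e^{-nh_{\rm top}+o(n)}$ [4]. Comparing the integral with sums over maximal separated sets, we get, for continuous $\psi$,
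$$
P(\psi)=h_{\rm top}+\lim_{n\to\infty}\frac1n\log\int e^{S_n\psi}\,d\lambda .
$$
For $\psi=\varphi+tf$, the integral equals $\langle L(t)^n1,1\rangle$. Hence $P(\varphi+tf)=h_{\rm top}+\log\Lambda(t)$ for small $t$. Applying this at each point of the interval proves analyticity.

Equilibrium states exist, because entropy is upper semicontinuous for $C^\infty$ maps [22]. Each of them satisfies $P(\varphi+tf)\ge P(\varphi)+t\mu(f)$ for all $t$. So $\mu(f)=\nu(fh_\varphi)$ for all $f\in\mathcal D$, which proves (i).

From $\nu\bar L=\nu$ and $\bar L(f\circ T\cdot h)=f\bar Lh$, we obtain
$$
\mu\Big(\prod_{j=0}^p f_j\circ T^{i_j}\Big)=\nu\big(f_p\bar L^{\,i_p-i_{p-1}}\cdots f_1\bar L^{\,i_1-i_0}f_0h_\varphi\big).
$$
This holds for $f_j\in\mathcal D$, and by continuity whenever the norms $\|f_j\|_{(a)}$ are finite. Writing $\bar L^{\,i_q-i_{q-1}}=\Pi+O(\vartheta^{i_q-i_{q-1}})$ gives (ii).

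The same formula gives $\int e^{zS_nf}d\mu=\Lambda^{-n}\nu(L(z)^nh_\varphi)$, which yields the expansion in (iii). The CLT follows by taking $z=it/\sqrt n$, and the cumulant bound by Cauchy's inequalities. $\square$

When the limiting variance is positive, this cumulant bound is the hypothesis of Statulevičius [23]. It gives Cramér's expansion for deviations of $S_nf$ up to a small multiple of $n$.

### 3.2. Example 2: Unimodular weights

Theorem 2.1 puts no restriction on the argument of $g$. We can therefore treat characteristic functions at all frequencies.

**Corollary 3.3.** *Let $f\in\mathcal D$ be real and let $s\in\mathbb R$. Either $e^{isf}=\zeta\,\psi\circ T/\psi$ almost everywhere, for a constant $\zeta$ and a measurable $\psi$ with $|\psi|=1$, or*
$$
\int u\;e^{isS_nf}\;v\circ T^n\,d\lambda\longrightarrow0
$$
*exponentially fast for all $u,v\in\mathcal D$.*

*Proof.* Let $g=e^{isf}$, so that the integral is $\langle L^nu,v\rangle$. By Theorem 2.1, it is a finite sum $\sum_ip_i(n)\zeta_i^n$, with polynomials $p_i$ and $|\zeta_i|\ge1$, plus an exponentially small term.

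The operator $L$ is unitary on $L^2(\lambda)$. An eigenfunction has constant modulus by ergodicity, and gives the first alternative. If there is none, Wiener's theorem shows that $|\langle L^nu,v\rangle|^2\to0$ in Cesàro mean. The finite sum must then vanish. $\square$

## 4. Application to empirical processes

We identify $\mathbb T^d$ with $[0,1)^d$. Let $\mathcal C$ be a class of nonempty convex Borel subsets of $[0,1)^d$. Assume that, for some $r$, it can be covered by $O(\eta^{-r})$ balls of radius $\eta$ in the Hausdorff distance. Rectangles, balls, ellipsoids of any orientation, and polytopes with a bounded number of vertices are examples.

**Theorem 4.1.** *There is $\kappa=\kappa(T,\sigma)>0$ such that, for every real $\varphi\in\mathcal D$ with $\operatorname{osc}\varphi<\kappa$, the empirical process*
$$
U_n(Y)=\frac1{\sqrt n}\sum_{i=1}^n\big(1_Y\circ T^i-\mu_\varphi(Y)\big),\qquad Y\in\mathcal C,
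$$
*converges in distribution under $\mu_\varphi$, in $\ell^\infty(\mathcal C)$, to a tight Gaussian process.*

Theorem 4.1 of [10] concerns the case $\varphi=0$. By ergodicity, $\mu_\varphi$ is singular as soon as it differs from $\lambda$. We therefore need to know that it gives little mass to thin sets. The next lemma is proved in the Appendix.

**Lemma 4.2.** *There is $\beta_1=\beta_1(T)$ such that, under (3.1), every nonnegative trigonometric polynomial $\psi$ with frequencies $|v|\le N$, where $N\ge2$, satisfies*
$$
\mu_\varphi(\psi)\le C_\varphi\,N^{\beta_1\operatorname{osc}\varphi}\int\psi\,d\lambda .
$$

*Proof of Theorem 4.1.* As $\mathcal D$ grows when $\sigma$ decreases, we may assume $\sigma\le1/10$. Let $\kappa=\min\{\log(1/\theta),1/(2\beta_1)\}$ and $\mu=\mu_\varphi$. Let $\mathcal A$ be the Banach space of real functions with $\|f\|_{(a)}<\infty$.

We use Theorem 2.1 of [10], together with the moment bound of [9, Theorem 4]. These results give the conclusion under the following three conditions.

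1. Every $f\in\mathcal A$ satisfies the CLT.
2. There is $\vartheta'<1$ such that, for centered $f\in\mathcal A$ with $\|f\|_\infty\le1$, the covariance in (3.5) with all $f_j=f$ is at most $C_p\|f\|_{L^2(\mu)}\|f\|_{(a)}^p(\vartheta')^{i_q-i_{q-1}}$.
3. The indicators $1_Y$ can be covered by polynomially many, in $1/\delta$, brackets $[l,u]$ with $0\le l\le u\le1$, $\ \|u-l\|_{L^2(\mu)}\le\delta$ and $\|l\|_{(a)},\|u\|_{(a)}\le\exp(C\delta^{-1/2})$.

Condition 1 is Theorem 3.2(iii). For condition 2, Hölder's inequality bounds the covariance by $2\|f\|^2_{L^2(\mu)}\|f\|_{(a)}^{p-1}$. We take the geometric mean of this bound and (3.5).

It remains to construct the brackets. Fix $Y'\in\mathcal C$. Let $\Delta_\eta$ be the closed Euclidean $\eta$-neighborhood of the image of $\partial Y'$ in the torus. By convexity, $\lambda(\Delta_\eta)\le C\eta$, uniformly in $Y'$.

Convolve $1_{\Delta_{2\eta}}$ with a product of Fejér kernels of degree about $C/\eta$. The result is at least $1/2$ on $\Delta_\eta$. Lemma 4.2 then yields $\mu(\Delta_\eta)\le C\eta^{1/2}$.

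If $Y\in\mathcal C$ is at Hausdorff distance less than $\eta$ from $Y'$, convexity gives $Y\triangle Y'\subset\Delta_\eta$. Let $\chi$ be a probability density supported in the unit ball, with $|\hat\chi(\xi)|\le Ce^{-c|\xi|^{1/2}}$, and let $\chi_\eta=\eta^{-d}\chi(\cdot/\eta)$. Define
$$
l=\chi_\eta*1_{Y'\setminus\Delta_{2\eta}},\qquad u=\chi_\eta*1_{Y'\cup\Delta_{2\eta}}.
$$
Then $l\le1_Y\le u$ and $u-l\le1_{\Delta_{3\eta}}$, so $\|u-l\|_{L^2(\mu)}\le C\eta^{1/4}$. Moreover, both $\|l\|_{(a)}$ and $\|u\|_{(a)}$ are at most
$$
C\sum_ve^{a|v|^\sigma-c(\eta|v|)^{1/2}}\le\exp\big(C\eta^{-\sigma/(1-2\sigma)}\big)\le\exp\big(C\eta^{-1/8}\big).
$$
Let $Y'$ run through an $\eta$-net of $\mathcal C$, with $\eta=c\delta^4$. This gives condition 3. $\square$

## 5. Proof of the main theorem

By homogeneity, we assume $\|g\|_\infty=1$. The constants $D,\beta,\alpha,\rho,\theta_0$ below depend only on $T$ and $\sigma$, and we choose them to be valid for $T^{-1}$ as well. Other constants may depend on $g$.

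### 5.1. Arithmetic estimates

**Lemma 5.1.** *There are $c>0$ and $D\ge1$, depending only on $T$, such that:*

(a) *$\min(|k^u|,|k^s|)\ge c|k|^{-d}$ for all $k\in\mathbb Z^d\setminus\{0\}$;*

(b) *$|B^nx-x|\ge cn^{-D}|x|$ for all $x\in E^c$ and $n\ge1$.*

*Proof.* By Kronecker's theorem, neither $E^s\oplus E^c$ nor $E^u\oplus E^c$ contains a nonzero integer vector. Katznelson's lemma [17, Lemma 3] states that the distance from $k\ne0$ to such a spectral subspace is at least $c|k|^{-d}$. This is (a).

Baker's theorem [1, Theorem 3.1] implies that $|\zeta^n-1|\ge cn^{-C}$ whenever $\zeta$ is algebraic, of modulus one, and not a root of unity. So the determinant of $B^n-I$ on $E^c$ is bounded below by a negative power of $n$. The entries of this matrix are $O(n^d)$, and (b) follows from Cramer's rule. $\square$

**Lemma 5.2.** *There is $\beta>0$ with the following property. Let $N\ge2$ and $\ell\ge\beta\log N$, and let $Wu=G\cdot u\circ T^\ell$ for a bounded function $G$. Then $\gamma^\ell\ge N$, and*
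$$
\sum_{|m|,|m'|\le N}|\widehat{We_m}(m')|^2\le\|G\|_\infty^2 .
$$

*Proof.* We have $\widehat{We_m}(m')=\hat G(m'-B^\ell m)$. Suppose that two different pairs $(m,m')$ give the same frequency. Then some $k\ne0$ satisfies $|k|\le2N$ and $|B^\ell k|\le2N$. Lemma 5.1(a) gives $2N\ge c\gamma^\ell(2N)^{-d}$, which is impossible if $\beta$ is large. The frequencies are therefore distinct, and Bessel's inequality applies. $\square$

### 5.2. Contraction at large neutral frequencies

A *word* of length $|W|=n$ is an operator
$$
W=e_{v_n}K\cdots e_{v_2}K\,e_{v_1}K,
$$
where $e_v$ acts by multiplication. Its *digits* are $v_1,\dots,v_n\in\mathbb Z^d$, and its *cost* is $c(W)=\sum_t|v_t|^\sigma$. The empty word is the identity. The digits are included in order to obtain Theorem 2.1(i).

Put
$$
w(k)=\exp\big(|k^s|^\sigma-|k^u|^\sigma\big),\qquad\|u\|_w=\sum_k|\hat u(k)|w(k),\qquad M=\|g\|_{(2)}\ge1,\qquad b=1-\gamma^{-\sigma}.
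$$
We have $w(k+v)\le e^{2|v|^\sigma}w(k)$ and $w(Bk)\le e^{-b|k^h|^\sigma}w(k)$. Hence
$$
\|Ke_k\|_w\le Me^{-b|k^h|^\sigma}w(k),\qquad\|Wu\|_w\le M^{|W|}e^{2c(W)}\|u\|_w.\tag{5.1}
$$
We also use the expansion
$$
We_k=\sum_{y_1,\dots,y_n}\hat g(y_1)\cdots\hat g(y_n)\,e_{k'},\qquad k'=B^nk+\sum_{t=1}^nB^{n-t}z_t,\quad z_t=y_t+v_t.\tag{5.2}
$$
With $\Sigma=\sum_t|z_t|^\sigma$, each term satisfies
$$
|k'^{\,s}|^\sigma\le\gamma^{-n\sigma}|k^s|^\sigma+\Sigma,\qquad|k^u|^\sigma\le\gamma^{-n\sigma}|k'^{\,u}|^\sigma+\Sigma,\tag{5.3}
$$
and we have
$$
\sum_{y_1,\dots,y_n}|\hat g(y_1)\cdots\hat g(y_n)|\,e^{2\Sigma}\le M^ne^{2c(W)}.\tag{5.4}
$$

Define
$$
\alpha=\frac1{2(2d+1+D+2/\sigma)},\qquad\theta_0=\exp\Big(-\frac\alpha{20\beta}\Big).
$$
For $k\in\mathbb Z^d$ with $R=|k^c|$ large, set
$$
N=R^2,\qquad\ell=\lceil\beta\log N\rceil,\qquad J=\lceil R^\alpha/\ell\rceil,\qquad n(k)=(J+2)\ell .
$$
Note that $n(k)\sim R^\alpha$ as $R\to\infty$.

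**Proposition 5.3.** *There are $a\ge3$ and $R_0$ such that, if $|k^c|\ge R_0$ and $|W|=n(k)$, then*
$$
\|We_k\|_w\le\theta_0^{\,n(k)}e^{a\,c(W)}w(k).
$$

*Proof.* Write $n=n(k)$. All estimates below hold for large $R$, uniformly in $k$ and $W$.

*Step 1: reduction to words of small cost.* For every $t>0$, the number of digit sequences of length $\ell$ and cost at most $4\rho\ell$ is bounded by
$$
e^{4t\rho\ell}\Big(\sum_ve^{-t|v|^\sigma}\Big)^\ell .
$$
The sum tends to $1$ as $t\to\infty$. Choosing first $t$ and then $\rho\in(0,1)$, we make this number at most $e^{\alpha\ell/(10\beta)}\le R^{\alpha/4}$.

Put $a=3+\rho^{-1}\log(M/\theta_0)$. If $c(W)\ge\rho n$, the proposition follows from (5.1). We assume from now on that $c(W)<\rho n$.

*Step 2: truncation.* Let $V=n^{2/\sigma}$, so that $|v_t|\le V\le N$. Split $W=W_{J+1}W_J\cdots W_0$ into words of length $\ell$. Let $g'=\sum_{|v|\le V}\hat g(v)e_v$, and let $W_i'$ be $W_i$ with $g'$ in place of $g$. Let $Q$ be the Fourier projection onto $\{m:|m^h|\le V\}$, and put
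$$
\widetilde W=W'_{J+1}\,Q\,W'_J\,Q\cdots W_1'\,Q\,W_0' .
$$
We have $\|g-g'\|_{(2)}\le\|g\|_{(3)}e^{-n^2}$. Also, by (5.1), $K(I-Q)$ has norm at most $Me^{-bn^2}$ for $\|\cdot\|_w$, and the same is true with $g'$ in place of $g$. Making the replacements one at a time, we get
$$
\|(W-\widetilde W)e_k\|_w\le CnM^ne^{-bn^2}e^{2c(W)}w(k)\le\tfrac12\theta_0^ne^{2c(W)}w(k).\tag{5.5}
$$
Set $u_0=QW_0'e_k$ and $u_i=QW_i'u_{i-1}$ for $1\le i\le J$. Thus $\widetilde We_k=W_{J+1}'u_J$.

*Step 3: the first and last blocks.* In the expansion (5.2) of $W_0'e_k$, the terms kept by $Q$ have $|k'^{\,u}|\le V\le\gamma^\ell$. For these terms, (5.3) gives $1\le e^{1+\Sigma}w(k)$. Likewise, if $|m^s|\le V$, every term of $W'_{J+1}e_m$ has $w(k')\le e^{1+\Sigma}$. By (5.4),
$$
\|u_0\|_{(0)}\le eM^\ell e^{2c(W_0)}w(k),\qquad\|\widetilde We_k\|_w\le eM^\ell e^{2c(W_{J+1})}\|u_J\|_{(0)}.\tag{5.6}
$$

*Step 4: the frequencies do not return.* After truncation, $|z_t|\le2V$ for all $t$. By (5.2), the Fourier coefficients of $u_i$ are supported in
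$$
\Omega_i=\big\{m\in\mathbb Z^d:\ |m^h|\le V,\ \ |m^c-B^{(i+1)\ell}k^c|\le Cn^{d+1}V\big\}.
$$
For $0\le i<i'\le J$, Lemma 5.1(b) gives
$$
|B^{(i'+1)\ell}k^c-B^{(i+1)\ell}k^c|\ge cn^{-D-d}R .
$$
Our choice of $\alpha$ ensures that $n^{2d+1+D}V=O(R^{1/2})$. Hence the sets $\Omega_0,\dots,\Omega_J$ are pairwise disjoint. They all lie in $\{|m|\le N\}$.

*Step 5: Bessel's inequality.* For $1\le i\le J$, define $s_i\ge0$ by
$$
s_i^2=\sum_{m\in\Omega_{i-1},\ m'\in\Omega_i}|\widehat{W_i'e_m}(m')|^2 .
$$
Then $\|u_i\|_{L^2}\le s_i\|u_{i-1}\|_{L^2}$.

We have $W_i'u=G_i\cdot u\circ T^\ell$, where $G_i$ depends only on the digits of $W_i$ and
$$
\|G_i\|_\infty\le(1+Ce^{-n^2})^\ell\le2 .
$$
Consider all the blocks with one given digit sequence. They share the function $G_i$, and by Step 4 they involve disjoint sets of pairs $(m,m')$. By Lemma 5.2, the sum of $s_i^2$ over these blocks is at most $4$. In particular, $s_i\le2$ for every $i$.

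Call $i$ light if $c(W_i)\le4\rho\ell$. Since $c(W)<2\rho J\ell$, the number $J'$ of light indices in $\{1,\dots,J\}$ is at least $J/2$. By Step 1, the sum of $s_i^2$ over the light indices is at most $4R^{\alpha/4}$. The inequality of arithmetic and geometric means now gives
$$
\prod_{i=1}^Js_i\le2^J\Big(\frac{4R^{\alpha/4}}{J'}\Big)^{J'/2}\le2^JR^{-\alpha J/8}=\exp\Big(-\frac{\alpha n}{16\beta}+o(n)\Big).
$$
The last equality holds because $J\log R\sim n/(2\beta)$.

Finally, $\|u_0\|_{L^2}\le\|u_0\|_{(0)}$ and $\|u_J\|_{(0)}\le CN^{d/2}\|u_J\|_{L^2}$. Since $M^{2\ell}N^{d/2}=R^{O(1)}=e^{o(n)}$, (5.6) yields
$$
\|\widetilde We_k\|_w\le\tfrac12\theta_0^ne^{2c(W)}w(k).
$$
Together with (5.5), this proves the proposition. $\square$

### 5.3. The Banach space

Set $\theta=\theta_0^{1/2}$ and $\epsilon=\alpha/2$, and let $\omega$ be as in Theorem 2.1. Then
$$
\omega(k)=e^{-|k^c|^\epsilon}w(k),\qquad\omega(k+v)\le e^{3|v|^\sigma}\omega(k).
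$$
We enlarge $R_0$ so that $w(k)\le\theta^{-n(k)}\omega(k)$ whenever $|k^c|\ge R_0$.

**Lemma 5.4.** *If $R_0$ is large enough, $|k^c|\ge R_0$ and $|W|\le n(k)$, then*
$$
|\langle1,We_k\rangle|\le\theta^{|W|}e^{2c(W)}\omega(k).
$$

*Proof.* Write $R=|k^c|$ and $n=n(k)$. Only the terms of (5.2) with $k'=0$ contribute. For these, $|k^u|^\sigma\le\Sigma$ by (5.3).

They also satisfy $k^c=-\sum_tB^{-t}z_t^c$. Therefore $\sum_t|z_t|\ge cRn^{-d}\ge R^{1/2}$, and $\Sigma\ge R^{\sigma/2}$. It follows that $1\le e^{2\Sigma-R^{\sigma/2}}w(k)$. By (5.4),
$$
|\langle1,We_k\rangle|\le M^ne^{2c(W)}e^{-R^{\sigma/2}}w(k).
$$
This suffices, because $n\sim R^\alpha$ and $\epsilon<\alpha\le\sigma/4$. $\square$

*Proof of Theorem 2.1.* Put $n(k)=1$ when $|k^c|<R_0$. For $h\in\mathcal D'$, define
$$
\|h\|_{\mathcal B}=\sup_{k\in\mathbb Z^d}\ \sup_{|W|<n(k)}\ \frac{|\langle h,We_k\rangle|}{\theta^{|W|}e^{a\,c(W)}\omega(k)} .
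$$
The empty word gives (iii). Consequently,
$$
|\langle h,u\rangle|\le\|h\|_{\mathcal B}\|u\|_w\qquad(u\in\mathcal D),\tag{5.7}
$$
and the elements of finite norm form a Banach space. By Lemma 5.4, this space contains the function $1$.

If $W$ is not empty, $e_vW$ is a word of the same length and of cost at most $c(W)+|v|^\sigma$. For the empty word, we use the bound on $\omega(k+v)$. In both cases we obtain
$$
\|e_vh\|_{\mathcal B}\le e^{a|v|^\sigma}\|h\|_{\mathcal B}.
$$
This proves (i), and shows that all elements of $\mathcal D$ have finite norm. We let $\mathcal B$ be the closure of $\mathcal D$.

To prove (ii), fix $k$ and a word $W$ with $|W|<n(k)$. We have $\langle Lh,We_k\rangle=\langle h,KWe_k\rangle$, and $KW$ is a word of length $|W|+1$ and cost $c(W)$. We claim that, unless $k$ lies in a finite set $F$,
$$
|\langle h,KWe_k\rangle|\le\theta^{|W|+1}e^{a\,c(W)}\omega(k)\|h\|_{\mathcal B}.\tag{5.8}
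$$
There are three cases.

- If $|W|+1<n(k)$, then (5.8) holds by the definition of the norm.
- If $|W|+1=n(k)$ and $|k^c|\ge R_0$, it follows from (5.7), Proposition 5.3 and the inequality $\theta_0^{n(k)}w(k)\le\theta^{n(k)}\omega(k)$.
- If $|k^c|<R_0$, then $W$ is empty. By (5.1) and (5.7), the left side is at most $Me^{R_0^\epsilon-b|k^h|^\sigma}\omega(k)\|h\|_{\mathcal B}$. This gives (5.8) for all but finitely many such $k$, and these exceptions form the set $F$.

For $k\in F$, the only term in $\|Lh\|_{\mathcal B}$ is $|\langle Lh,e_k\rangle|/\omega(k)$. This proves (2.1). By (5.7), $L$ is bounded. It preserves $\mathcal D$, and hence $\mathcal B$.

Finally, the unit ball of $\mathcal B$ is totally bounded for the norm
$$
\|h\|_*=\sup_k\frac{|\langle h,e_k\rangle|}{(1+|k|)\,\omega(k)},
$$
and $h\mapsto\langle h,u\rangle$ is continuous for this norm when $u\in\mathcal D$. Iterating (2.1), we obtain
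$$
\|L^nh\|_{\mathcal B}\le\theta^n\|h\|_{\mathcal B}+C_n\|h\|_* .
$$
By Hennion's theorem [14], these two properties imply that the essential spectral radius is at most $\theta$. $\square$

## Appendix

*Proof of Lemma 4.2.* We may assume that $N$ is large. Let $j$ be the least integer with $\gamma^j\ge N^{2d+1}$. Put $u=\bar L^n1$ and $f=\Lambda^{-n}K^n1$. By Theorem 3.1,
$$
\langle h_\varphi,1\rangle\,\mu_\varphi(\psi)=\lim_{n\to\infty}\Lambda^{-2j}\int(K^jf)\,\psi\,(L^ju)\,d\lambda .
$$
All the functions here are nonnegative, and $\Lambda\ge\min g$. So the expression under the limit is at most
$$
e^{2j\operatorname{osc}\varphi}\int(f\circ T^j)\,\psi\,(u\circ T^{-j})\,d\lambda .
$$
For large $n$, (3.2) and (3.3) give $|\hat u|\le C\omega$ and $|\hat f|\le C\omega^*$. Also $|\hat\psi|\le\int\psi\,d\lambda$. As $j=O(\log N)$, it suffices to bound
$$
\sum_{|k-k'|\le N}\omega^*(B^{-j}k)\,\omega(B^jk')\tag{A.1}
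$$
uniformly in $N$.

Let $\Gamma=\gamma^{j\sigma}$, so that $\Gamma\ge\max(2,N^\sigma)$. We have $|k^u|^\sigma\le|k'^{\,u}|^\sigma+N^\sigma$ and $|k'^{\,s}|^\sigma\le|k^s|^\sigma+N^\sigma$. Hence the general term of (A.1) is at most
$$
\exp\Big(2-\frac\Gamma2\big(|k^s|^\sigma+|k'^{\,u}|^\sigma\big)-|B^{-j}k^c|^\epsilon\Big).
$$
Put $H=\max(|k|,|k'|)$. The term with $H=0$ equals $1$.

If $0<H\le N^2$, Lemma 5.1(a) gives $\max(|k^s|,|k'^{\,u}|)\ge cN^{-2d}$. Each of these $O(N^{3d})$ terms is therefore $O(e^{-cN^\sigma})$.

If $H>N^2$, we use $H\le|k^s|+|k'^{\,u}|+|k^c|+2N$. One of the first three summands is at least $H/6$. Since $|B^{-j}k^c|\ge cj^{-d}|k^c|$ and $j^d\le CH^{1/2}$, the term is $O(\exp(-cH^{\epsilon/2}))$. These bounds are summable over $(k,k')$, so (A.1) is bounded. $\square$
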